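\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Dinf}{\Delta_\infty}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Lip}{Lip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[The infinity obstacle problem]{Optimal regularity across the free boundary\\ for the infinity obstacle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Obstacle problem; infinity Laplacian; free boundary; optimal regularity; semiconvexity}
\subjclass[2020]{35B65, 35R35, 35J94}

\begin{document}

\begin{abstract}
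We prove that solutions of the zero obstacle problem for the infinity Laplacian, with constant right-hand side, are of class $C^{1,\frac13}$ in a full neighbourhood of every regular free boundary point, in every dimension. The exponent is optimal and the estimate is dimension-free. We also obtain a dichotomy between regular and singular points, the generic absence of singular points, and the convexity of global solutions.
\end{abstract}

\maketitle

\section{Introduction}

The main regularity conjecture for the infinity Laplacian $\Dinf u=\langle D^2u\,Du,Du\rangle$ predicts that no solution is worse than Aronsson's function
$$|x_1|^{\frac43}-|x_2|^{\frac43},$$
whose gradient is H\"older continuous with exponent $1/3$. After the work of Savin \cite{S} and of Evans and Savin \cite{ESa}, Xu \cite{X} recently proved the conjecture for infinity harmonic functions in the plane. In higher dimensions, Evans and Smart \cite{ESm} obtained everywhere differentiability, and the preprint \cite{O} gives $C^{1,\alpha}$ estimates with a non-explicit exponent. As far as we know, in dimension $d\ge3$ the exponent $1/3$ has been reached on open sets only for solutions of a special form, such as those with separated variables \cite{ART}.

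Rossi, Teixeira and Urbano \cite{RTU} found the same exponent in the obstacle problem
\begin{equation}\label{P}
u\ge0\ \text{ and }\ \Dinf u\le 1\ \text{ in }\Omega\subset\R^d,\qquad \Dinf u=1\ \text{ in }\{u>0\},
\end{equation}
where they also allow a variable right-hand side. They showed that $u$ grows like $r^{4/3}$ from each free boundary point, and that the free boundary is porous. The growth estimate is pointwise: it does not compare the gradients at two nearby points of $\{u>0\}$. Analogous results for dead cores are in \cite{ALT}. For that problem, Chen and Jiang \cite{CJ} recently proved that the positivity set has a tangent ball at every free boundary point, so that the free boundary is rectifiable and has locally finite $(d-1)$-dimensional measure.

In this paper we obtain the optimal regularity on open sets, in every dimension. Our main result, Theorem \ref{main}, says that if $u$ solves \eqref{P} in $B_1$ and vanishes in $B_\delta$, then
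$$|Du(x)-Du(y)|\le 30\,|x-y|^{\frac13}\qquad\text{for all }x,y\in B_{\sqrt\delta/30}.$$
Since $\sqrt\delta\gg\delta$, the estimate crosses the free boundary. It leads to a counterpart of the classical theory of the obstacle problem \cite{Caf,FRS}.
\begin{itemize}
\item Each free boundary point is regular or singular. Near a regular point, $u$ is $C^{1,\frac13}$ and the free boundary is the graph of a semiconcave function. At a singular point, the contact set is quadratically close to a hyperplane (Theorem \ref{dich}).
\item In a class of boundary data that accounts for all local solutions, an open and dense subset produces no singular points. For these data $u$ is $C^{1,\frac13}$ in a neighbourhood of the whole contact set (Theorem \ref{generic}).
\item Every solution in $\R^d$ with a nonempty contact set is convex and satisfies the sharp bound $|Du(x)-Du(y)|^3\le12|x-y|$ (Theorem \ref{global}).
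\end{itemize}
We do not settle the conjecture for general infinity harmonic functions, and we obtain no $C^{1,\frac13}$ estimate in a neighbourhood of a singular point.

\medskip

The proof has two parts. A Legendre transform shows that semiconvex supersolutions are $C^{1,\frac13}$; for semiconvex solutions, $C^1$ regularity is due to Crasta and Fragal\`a \cite{CF}. The harder part is to prove semiconvexity with no information on the boundary data. We use a three-point maximum principle in the tradition of Korevaar \cite{K}. Convexity arguments for $\Dinf$ appear in \cite{CF}, and a different three-point estimate in \cite{O}. To localize, we add a variable, as in Aronsson's example, and replace the midpoint of two points by a point defined through a Lorentzian quadratic form. The second variation can then be computed exactly, and it has the right sign where the gradient of the lifted function is spacelike or null. The remaining region is removed by a device akin to the patching of Crandall, Gunnarsson and Wang \cite{CGW}.

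\medskip

The short section \ref{S2} treats the variational problem of \cite{RTU}, for which we prove the sharp growth at contact points without the extra hypothesis made there. Section \ref{S3} gives a formula for the contact set of \eqref{P}. The main estimate is proved in section \ref{S4}, and its consequences in section \ref{S5}. An appendix contains an explicit solution showing that the conclusions at regular points cannot be improved.

\section{The variational $\infty$--obstacle problem and the rate of detachment}\label{S2}

The limit of the $p$-obstacle problems as $p\to\infty$ is the least infinity superharmonic function above the obstacle $\Psi$ with the given boundary values \cite{RTU}. The growth estimate of \cite{RTU} applies to it under the assumption that $\Dinf(u-\Psi)$ is bounded. This assumption can be dropped for $C^{1,1}$ obstacles.

\begin{theorem}
Let $u\in C(B_1)$ be infinity superharmonic, with $u\ge\Psi$ and $u(0)=\Psi(0)$. Suppose that $|\Psi(x)-\Psi(0)-p\cdot x|\le A|x|^2$ in $B_1$, where $|p|\le A$. Then
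$$0\le u(x)-\Psi(x)\le 30A\,|x|^{\frac43}\quad\text{in }B_{1/12}.$$
\end{theorem}

\begin{proof}
We may assume $A=1$ and $u(0)=0$. Write $p=|p|e$ with $|e|=1$. By comparison with cones, $m(y,r):=\min_{\overline B_r(y)}u$ is a concave function of $r\ge0$ (see \cite{CEG,C}). Fix $x\in B_{1/12}\setminus\{0\}$ and put $t=|x|^{2/3}<1/5$.

For small $\epsilon>0$ we have $m(\epsilon e,\epsilon)\le0$, so by concavity
$$m(\epsilon e,t)\le(1-t/\epsilon)\,u(\epsilon e)\le-(t-\epsilon)(|p|-\epsilon).$$
Letting $\epsilon\to0$, we find $y\in\overline B_t$ with $p\cdot y-t^2\le u(y)\le-|p|t$. The vector $a=y+te$ then satisfies $|p||a|^2\le 2t(|p|t+p\cdot y)\le2t^3$. With $r=|x-y|\le2t$, it follows that
$$|p|r\le|p|\,\frac{r^2+t^2}{2t}\le|p|t+p\cdot x+\frac{|p|}{2t}\big(|x|^2+2|x||a|\big)\le|p|t+p\cdot x+2t^2.$$
Now $m(x,r)\le u(y)$ and $m(x,2r)\ge p\cdot x-2|p|r-25t^2$. Therefore
$$u(x)\le 2m(x,r)-m(x,2r)\le p\cdot x+29t^2,$$
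and the result follows.
\end{proof}

The exponent is optimal even for analytic obstacles: near the point $(1,0)$, take $\Psi=-|x_1|^{4/3}$ and $u=\Psi+|x_2|^{4/3}$.

\section{The zero obstacle problem and a formula for the contact set}\label{S3}

From now on, a \emph{solution} is a continuous function satisfying \eqref{P} in the viscosity sense, and $K=\{u=0\}$ is its contact set. The rescalings $r^{-4/3}u(x_0+rx)$ of a solution are solutions. The one-dimensional profile is
$$b(t)=\tfrac14(3t_+)^{\frac43},\qquad b'(t)=(3t_+)^{\frac13},\qquad (b')^2b''=1\ \text{ for }t>0,$$
and we define $w\ge0$ by $u=b(w)$. The functions $b(s\pm|x-y|)$ satisfy $\Dinf=1$ where they are positive and $x\ne y$. For $s\le0$, the function $b(s+|x-y|)$ is a solution in $\R^d$.

We use the following comparison principle. Let $G$ be bounded and open, and let $v_1,v_2\in C(\overline G)$ satisfy $\Dinf v_1\ge1$ in $G\cap\{v_1>0\}$, and $v_2\ge0$, $\Dinf v_2\le1$ in $G$. If $v_1\le v_2$ on $\partial G$, then $v_1\le v_2$ in $G$. This is the comparison theorem of Lu and Wang \cite{LW}, applied in $G\cap\{v_1>0\}$. As in \cite{LW,RTU}, Perron's method then gives a unique solution in $C(\overline G)$ for any continuous nonnegative boundary values. Cones serve as upper barriers, and the functions $b(\rho-|x-y|)-c$ as lower barriers.

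\begin{lemma}\label{lip}
If $u$ is a solution in $\Omega$, then $w$ is $1$-Lipschitz on the set
$$\Omega'=\{y\in\Omega:\ \dist(y,K)<\dist(y,\partial\Omega)\}.$$
\end{lemma}

\begin{proof}
If $0<\rho\le w(y)$ and $\rho<\dist(y,\partial\Omega)$, comparison in $B_\rho(y)\setminus\{y\}$ gives $u(x)\ge b(\rho-|x-y|)$. Hence
$$w(x)\ge\min\{w(y),\dist(y,\partial\Omega)\}-|x-y|,\qquad x,y\in\Omega.$$
For $y\in\Omega'$, choosing $x\in K$ with $|x-y|<\dist(y,\partial\Omega)$ shows that the minimum equals $w(y)$.
\end{proof}

\begin{proposition}\label{formula}
Let $G$ be bounded and open, and let $\gamma\colon\partial G\to[0,\infty)$ be $1$-Lipschitz. If $u\in C(\overline G)$ is the solution with $u=b(\gamma)$ on $\partial G$, then
$$K\cap G=\{x\in G:\ F(x)\le0\},\qquad F(x):=\max_{y\in\partial G}\big(\gamma(y)-|x-y|\big).$$
\end{proposition}

\begin{proof}
For $y\in\partial G$, the function $b(\gamma(y)-|\cdot-y|)$ lies below $u$ on $\partial G$, hence in $G$. So $u>0$ wherever $F>0$. If $F(x)\le0$, the solution $b(|\cdot-x|)$ lies above $u$ on $\partial G$, hence in $G$, and $u(x)=0$.
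\end{proof}

By Lemma \ref{lip}, the proposition applies to any solution in any $G\Subset\Omega'$, in particular near any free boundary point. It implies the tangent ball property, which Chen and Jiang \cite{CJ} obtained for dead cores by the same radial comparisons. It also identifies the possible contact sets.

\begin{corollary}\label{char}
A nonempty compact set $K$ is the contact set of a solution in some neighbourhood of $K$ if, and only if, $\R^d\setminus K$ is a union of open balls of one fixed radius.
\end{corollary}

\begin{proof}
Let $G_\rho=\{\dist(\cdot,K)<\rho\}$. If $K$ is a contact set, apply Proposition \ref{formula} in $G_\rho$ with $\rho$ small. The set $G_\rho\setminus K$ is covered by balls that miss $K$ and have radii at least $\min_{\partial G_\rho}w>0$. Every point outside $G_\rho$ is the centre of a ball of radius $\rho$ that misses $K$.

Conversely, let $\rho$ be the given radius and solve \eqref{P} in $G_\rho$ with $\gamma\equiv\rho$. Then $F\le0$ on $K$. A point of $G_\rho\setminus K$ is at distance less than $\rho$ from the complement of $G_\rho$, hence from $\partial G_\rho$, so $F>0$ there.
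\end{proof}

In particular, every compact subset of a hyperplane is a contact set.

\section{Semiconvexity and $C^{1,\frac13}$--regularity across the free boundary}\label{S4}

We first explain why a lower bound for the Hessian is enough. For a symmetric matrix $A$ we write $A[\xi]=\langle A\xi,\xi\rangle$.

\begin{lemma}\label{semi}
Let $\Dinf u\le1$ in the viscosity sense.
\begin{enumerate}
\item[(i)] Suppose that $u$ is $L$-Lipschitz in $B_\rho$ and that $u+\frac\Lambda4|x|^2$ is convex there, for some $\Lambda>4L/\rho$. Then $u$ is differentiable in $B_{\rho/2}$ and, in this ball,
$$|Du(x)-Du(y)|\le\big(12(1+\Lambda L^2)\,|x-y|\big)^{\frac13}+3\Lambda|x-y|.$$
\item[(ii)] If $u$ is convex in $\R^d$, then $u$ is differentiable and $|Du(x)-Du(y)|^3\le12|x-y|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $v=u+\frac\Lambda2|x|^2$. Take $x_0,x_1\in B_{\rho/2}$ and subgradients $q_i=p_i+\Lambda x_i$ of $v$ at $x_i$, so that $|p_i|\le L$. Put $r=|x_1-x_0|$ and $q_1-q_0=\ell e$, with $\ell\ge0$ and $|e|=1$. For $0\le t\le\ell$, let $q(t)=q_0+te$ and
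$$g(t)=\max_{x\in\overline B_\rho}\big(q(t)\cdot x-v(x)\big).$$
Since $v$ is uniformly convex, the maximizer $x(t)$ is unique and $\frac2\Lambda$-Lipschitz in $t$. We have $x(0)=x_0$, $x(\ell)=x_1$, and $g'(t)=x(t)\cdot e$ is nondecreasing. The maximizer lies in the open ball, because $|q(t)|\le L+\Lambda\rho/2<\Lambda\rho-L$. Hence $p(t):=q(t)-\Lambda x(t)$ satisfies $|p(t)|\le L$.

Let $t\in(0,\ell)$ be a point where $g''(t)$ exists, and let $a>g''(t)$. For small $\sigma$,
\begin{align*}
v(y)&\ge q(t+\sigma)\cdot y-g(t+\sigma)\\
&\ge v(x(t))+q(t)\cdot(y-x(t))+\sigma\,e\cdot(y-x(t))-\tfrac a2\sigma^2 .
\end{align*}
The choice $\sigma=e\cdot(y-x(t))/a$ gives a polynomial that touches $u$ from below at $x(t)$, with gradient $p(t)$ and Hessian $\frac1ae\otimes e-\Lambda I$. Thus $(p(t)\cdot e)^2/a-\Lambda|p(t)|^2\le1$. With $M=1+\Lambda\max_t|p(t)|^2$, we conclude that
$$\int_0^\ell(p(t)\cdot e)^2\,dt\le M\big(g'(\ell)-g'(0)\big)\le Mr.$$
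The function $p(t)\cdot e=q_0\cdot e+t-\Lambda g'(t)$ differs from $t+c$ by at most $\Lambda r/2$, for a suitable constant $c$. Since $\int_0^\ell(t+c)^2dt\ge\ell^3/12$, we obtain
$$\sqrt{\ell/12}\,\big(\ell-\sqrt3\Lambda r\big)\le\sqrt{Mr}.$$
It follows that
\begin{equation}\label{leg}
|p_1-p_0|\le\ell+\Lambda r\le(12Mr)^{\frac13}+3\Lambda r.
\end{equation}
For $x_0=x_1$ this shows that the subgradient is unique, and (i) follows.

(ii) Repeat the argument in $\R^d$ with any $\Lambda>0$. Since $|p(t)-p_0|\le3\ell$ and $\ell\le|p_1-p_0|+\Lambda r$, we have $M\to1$ as $\Lambda\to0$. Now pass to the limit in \eqref{leg}.
\end{proof}

\begin{remark}
By (i), every locally semiconcave solution of $-\Dinf u=1$ is locally $C^{1,\frac13}$, in any dimension. This covers the solutions with zero boundary values in convex domains that are shown in \cite{CF} to be locally semiconcave and $C^1$.
\end{remark}

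We turn to semiconvexity. Until the end of this section, $u$ is a solution in $B_1$ with $u(0)=0$. Let $S(x)=\lim_{r\to0}\Lip(u,B_r(x))$ be its local Lipschitz constant. By Lemma \ref{lip},
\begin{equation}\label{Sbound}
S(x)\le b'(w(x))\le b'(|x|)\quad\text{in }B_{1/2}.
\end{equation}
The next lemma is the inhomogeneous version of the increasing slope estimate of \cite{CEG,C}.

\begin{lemma}\label{ascent}
Suppose that $u(x)>0$, $b'(s)\le S(x)$ and $\overline B_T(x)\subset B_1$. Then there is a $1$-Lipschitz curve $\zeta$ on $[0,T]$ with $\zeta(0)=x$ and
$$u(\zeta(t))-b(s+t)\ge u(x)-b(s),\qquad 0\le t\le T.$$
\end{lemma}

\begin{proof}
If $s<0$, the curve can wait at $x$ until $t=-s$, so we assume $s\ge0$. Fix $0<\rho\le T$ and write $M(y)=\max_{\overline B_\rho(y)}u$. If $\sigma\ge0$ and $M(y)\le u(y)+b(\sigma+\rho)-b(\sigma)$, comparison in the punctured ball gives
\begin{equation}\label{cone}
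u\le u(y)+b(\sigma+|\cdot-y|)-b(\sigma)\quad\text{in }\overline B_\rho(y).
\end{equation}
We claim that $M(x)\ge u(x)+b(s+\rho)-b(s)$. Suppose not. If $s>0$, then \eqref{cone} holds for some $\sigma<s$ and all $y$ near $x$, which gives $S(x)\le b'(\sigma)<b'(s)$. If $s=0$, then $u\le u(x)-\epsilon+b(|\cdot-x|)$ on $\partial B_\rho(x)$ for some $0<\epsilon<u(x)$, hence also at $x$. Both conclusions are absurd.

So $M(x)=u(x)+b(\sigma+\rho)-b(\sigma)$ for some $\sigma\ge s$. By \eqref{cone}, the maximum is attained at a point $x_1\in\partial B_\rho(x)$ with $S(x_1)\ge b'(\sigma+\rho)\ge b'(s+\rho)$. We can therefore repeat the step from $(x_1,s+\rho)$. Taking $\rho=T/n$ and letting $n\to\infty$, the resulting polygonal curves subconverge to the required curve.
\end{proof}

We now add a variable and set
$$U(x,s)=u(x)-b(s).$$
Formally, $D^2U[(Du,b')]=0$ where $u>0$ and $s>0$. Only the region where $b'(s)\le|Du(x)|$ will be useful, and we isolate it as follows. On $Q=\overline B_{1/8}\times[-\frac18,\frac18]$ define
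$$V(x,s)=\sup_\zeta\ \min_{s\le t\le1/4}U(\zeta(t),t),\qquad \cZ=\{Z\in Q:\ V(Z)\ge0\},$$
where the supremum is over $1$-Lipschitz curves $\zeta\colon[s,\frac14]\to\R^d$ with $\zeta(s)=x$. These curves stay in $\overline B_{1/2}$. By the Arzel\`a--Ascoli theorem, the supremum is attained and $V$ is upper semicontinuous, so $\cZ$ is compact. Clearly $V\le U$. By Lemma \ref{ascent} and \eqref{Sbound},
\begin{equation}\label{VU}
V(x,s)=U(x,s)\ge0\qquad\text{if }u(x)>0\text{ and }b'(s)\le S(x).
\end{equation}

\begin{lemma}\label{jets}
Let $Z=(z,\sigma)\in\cZ$ be an interior point of $Q$ with $u(z)>0$. Suppose that $\varphi\in C^2$ touches $V|_\cZ$ from above at $Z$, and write $D\varphi(Z)=(p,-\tau)$. Then
$$0\le\tau\le|p|\qquad\text{and}\qquad D^2\varphi(Z)[(p,\tau)]\ge0.$$
\end{lemma}

\begin{proof}
Let $\zeta$ be an optimal curve for $V(Z)$, and write $\zeta(\sigma+\epsilon)=z+\epsilon v_\epsilon$ with $|v_\epsilon|\le1$. We have $V\ge V(Z)$ along the curve, so it stays in $\cZ$ for small $\epsilon>0$, and
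$$\epsilon\,(p\cdot v_\epsilon-\tau)+\tfrac12\epsilon^2D^2\varphi(Z)[(v_\epsilon,1)]+o(\epsilon^2)\ge0.$$
Thus $\tau\le|p|$. If $\tau=|p|>0$, then $p\cdot v_\epsilon\le\tau$ and $v_\epsilon\to p/|p|$, and the conclusion follows. If $\tau=|p|=0$, it is trivial.

Suppose then that $\tau<|p|$. We claim that $U\le\varphi$ near $Z$. Choose a unit vector $e$ with $p\cdot e>\tau$ and put $E=(e,1)$. Let $B\subset Q$ be a ball of radius $4t_0$ around $Z$ in which $u>0$ and $\partial_E\varphi>0$, and such that $V\le\varphi$ on $\cZ\cap B$. Let $W=B\cap\{U>\varphi\}$. By \eqref{VU}, $S(x)<b'(s)$ at every point $(x,s)\in W$. So in $W$ the function $U$ decreases in the direction $E$, while $\varphi$ increases. Consequently, if $Y\in W$ and $|Y-Z|<t_0$, then
$$Y-tE\in W\quad\text{and}\quad U(Y-tE)\ge U(Y),\qquad 0\le t\le t_0.$$
If $Z\in\overline W$, we may let $Y\to Z$ and obtain $U(Z-tE)\ge U(Z)\ge V(Z)$ for these $t$. Following this segment and then $\zeta$, we see that $V(Z-t_0E)\ge V(Z)\ge0$. Hence $\varphi(Z-t_0E)\ge\varphi(Z)$, which contradicts $\partial_E\varphi>0$. The claim is proved.

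Since $U(Z)\ge V(Z)=\varphi(Z)$, the function $\varphi$ touches $U$ from above at $Z$. So $\tau=b'(\sigma)\ge0$, and $p\ne0$. Put $l(y)=\sigma+\tau\,p\cdot(y-z)/|p|^2$, which is constant if $\sigma\le0$. The $C^2$ function $\varphi(y,l(y))+b(l(y))$ touches $u$ from above at $z$ and has gradient $p$ there. Its infinity Laplacian at $z$ equals $D^2\varphi(Z)[(p,\tau)]+1$ if $\sigma>0$, and $D^2\varphi(Z)[(p,\tau)]$ otherwise. As $\Dinf u\ge1$ near $z$, the lemma follows.
\end{proof}

We can now prove the key inequality. When equality holds in \eqref{adm} and $h\ne0$, the point $z$ lies on the geodesic that joins $\theta z\pm h$ in the Poincar\'e metric of $B_R$, provided these two points belong to $B_R$.

\begin{proposition}\label{three}
Let $u$ be a solution in $B_1$ that vanishes in $B_\delta$, $0<\delta<1$, and put $R^2=\delta/40$. If $\theta>1$, $\theta z\pm h\in B_1$ and
\begin{equation}\label{adm}
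\theta|z|^2+\frac{|h|^2}{\theta-1}\le R^2,
\end{equation}
then
$$u(z)\le\tfrac12u(\theta z+h)+\tfrac12u(\theta z-h).$$
\end{proposition}

\begin{proof}
Suppose that the inequality fails by an amount $m>0$ at some triple $(z_0,h_0,\theta_0)$. Then $u(z_0)>0$, so $\delta<|z_0|\le R$ and $R<1/40$. Given $x_1,x_2\in\R^d$, $s\ge0$ and $\theta\ge1$, we write
$$x=\frac{x_1+x_2}2,\quad h=\frac{x_1-x_2}2,\quad X=(x,s),\quad \Gamma=\frac{|x|^2-s^2}{\theta}+\frac{|h|^2}{\theta-1}.$$
For $\theta=1$ the last quotient is $0$ if $h=0$ and $+\infty$ otherwise, so that $\Gamma$ is lower semicontinuous.

\smallskip
\noindent\emph{Step 1: localization.} Assume that $\theta>1$, that $\Gamma\le2R^2$, and that $z=x/\theta$ satisfies $|z|\le\frac18$, $u(z)>0$ and $s/\theta\le w(z)$. By Lemma \ref{lip}, $0<w(z)\le|z|-\delta$. Hence
$$\frac{|x|^2-s^2}\theta=\theta\Big(|z|-\frac s\theta\Big)\Big(|z|+\frac s\theta\Big)\ge\delta|x|.$$
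Since $2R^2=\delta/20$, this gives
\begin{equation}\label{loc}
s\le|x|\le\frac1{20},\qquad\theta=\frac{|x|}{|z|}\le\frac1{20\delta},\qquad|h|\le\sqrt{2R^2\theta}\le\frac1{20}.
\end{equation}
In particular, \eqref{loc} holds for $(z_0,h_0,\theta_0)$ with $s=0$.

\smallskip
\noindent\emph{Step 2: an interior maximum.} Fix $\lambda>1$ with $(\lambda-1)b(\frac18)<m$. Let $\beta(t)=C(t-R^2)_+^3$, with $C$ so large that $\beta(2R^2)\ge(1+\lambda)b(\frac18)$. For $j\in\mathbb N$, set
$$\phi=\frac j2\Big|Z-\frac X\theta\Big|^2+\beta(\Gamma)-\lambda b(s),\qquad \Phi=V(Z)-\tfrac12u(x_1)-\tfrac12u(x_2)-\phi.$$
We maximize the upper semicontinuous function $\Phi$ over the compact set
$$Z\in\cZ,\qquad|x_1|,|x_2|\le\tfrac18,\qquad0\le s\le\tfrac18,\qquad1\le\theta\le1/\delta.$$
By \eqref{VU}, $V(z_0,0)=u(z_0)$, so the maximum is at least $m$. As $j\to\infty$, the maximum points subconverge to a point at which $Z=X/\theta\in\cZ$ and
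\begin{equation}\label{limit}
V(Z)-\tfrac12u(x_1)-\tfrac12u(x_2)+\lambda b(s)-\beta(\Gamma)\ge m.
\end{equation}
At this point $\Gamma\le2R^2$, by the choice of $C$. Also $\theta>1$, since otherwise $h=0$ and the left-hand side of \eqref{limit} is at most $(\lambda-1)b(s)<m$. With $z=x/\theta$, the inequalities $0\le V(Z)\le U(Z)$ give $s/\theta\le w(z)$. Finally $u(z)>0$, since otherwise $s=0$ and the left-hand side of \eqref{limit} is nonpositive. So \eqref{loc} holds at the limit point.

We may therefore fix $j$ and a maximum point at which $Z=(z,\sigma)$ is interior to $Q$, $u(z)>0$, $|x_i|<\frac18$, $s<\frac18$ and $1<\theta<1/\delta$. Put
$$P=j\Big(Z-\frac X\theta\Big)=(p,-\tau),\qquad P^*=(p,\tau),\qquad k=2\beta'(\Gamma)\ge0.$$
We claim that $s>0$. If $s=0$, increasing $s$ to $\epsilon$ changes $\phi$ by $\tau\epsilon/\theta+O(\epsilon^2)-\lambda b(\epsilon)$. This must be nonnegative, so $\tau>0$, that is, $\sigma<0$. But then \eqref{VU} shows that $Z$ is interior to $\cZ$ and that $V$ does not depend on its last variable near $Z$. This forces $\tau=0$, a contradiction.

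Thus $\phi$ is $C^2$ near the maximum point, and $\partial_s\phi=\partial_\theta\phi=0$ there.

\smallskip
\noindent\emph{Step 3: the variation.} We move all the variables along a straight line, with velocity $\xi$ given by
$$\dot Z=\frac{P^*}{\theta^2},\qquad\dot X=\frac{P^*-kX}\theta,\qquad\dot h=-\frac{kh}{\theta-1},\qquad\dot\theta=-k.$$
Direct differentiation gives $D_Z\phi=P$, $D_x\phi=-\dot x$, $D_h\phi=-\dot h$ and $\partial_s\phi=\dot s-\lambda b'(s)$. Hence
\begin{equation}\label{first}
D_{x_i}\phi=-\tfrac12\dot x_i\quad(i=1,2),\qquad\dot s=\lambda b'(s).
\end{equation}
Let $H=P\cdot P^*=|p|^2-\tau^2$ and $\theta(t)=\theta-kt$. Along the line,
$$X(t)=\theta(t)\frac X\theta+\frac t\theta P^*,\qquad h(t)=(\theta(t)-1)\frac h{\theta-1}.$$
It follows that
$$Z(t)-\frac{X(t)}{\theta(t)}=\frac Pj-\frac{kt^2}{\theta^2\theta(t)}P^*$$
and
$$\Gamma(t)=\Gamma+t\left(\frac{2P\cdot X}{\theta^2}-k\,\frac{|x|^2-s^2}{\theta^2}-k\,\frac{|h|^2}{(\theta-1)^2}\right)+\frac{t^2H}{\theta^2\theta(t)}.$$
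The coefficient of $t$ in the last formula is $2\partial_\theta\phi=0$. Using \eqref{first} and $(b')^2b''=1$, we obtain
\begin{equation}\label{second}
D^2\phi[\xi]=-\frac{2kH}{\theta^3}+\frac{kH}{\theta^3}-\lambda b''(s)\dot s^2=-\frac{kH}{\theta^3}-\lambda^3.
\end{equation}

\smallskip
\noindent\emph{Step 4: conclusion.} We use the theorem on sums \cite[Theorem 3.2]{CIL}, which holds for upper semicontinuous functions on locally compact sets. We apply it to $V|_\cZ$, to two copies of $-u/2$, and to the zero function of $(s,\theta)$. For each $\epsilon>0$, it provides symmetric matrices $A_0,\dots,A_3$ such that
$$(P,A_0)\in\overline J^{2,+}_\cZ V(Z),\qquad(\dot x_i,-2A_i)\in\overline J^{2,-}u(x_i)\ \ (i=1,2),\qquad A_3\ge0,$$
and
$$\operatorname{diag}(A_0,\dots,A_3)\le D^2\phi+\epsilon(D^2\phi)^2.$$
The conclusions of Lemma \ref{jets} are preserved under limits of jets, so $H\ge0$ and $A_0[P^*]\ge0$. Since $\Dinf u\le1$ in all of $B_1$, we also have $A_i[\dot x_i]\ge-\frac12$ for $i=1,2$. We evaluate the matrix inequality at $\xi$ and let $\epsilon\to0$. By \eqref{second},
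$$-1\le D^2\phi[\xi]\le-\lambda^3.$$
This contradicts $\lambda>1$.
\end{proof}

\begin{theorem}[$C^{1,\frac13}$--regularity across the free boundary]\label{main}
Let $u$ be a solution of \eqref{P} in $B_1\subset\R^d$ that vanishes in $B_\delta$, $0<\delta<1$. Then $u$ is semiconvex and differentiable in $B_{\sqrt\delta/30}$, and
$$|Du(x)-Du(y)|\le30\,|x-y|^{\frac13},\qquad x,y\in B_{\sqrt\delta/30}.$$
\end{theorem}

\begin{proof}
Let $R^2=\delta/40$ and $L=b'(R/2)=(3R/2)^{1/3}$. By \eqref{Sbound}, $u$ is $L$-Lipschitz in $B_{R/2}$. Let $x\pm h\in B_{R/2}$ with $h\neq0$, and put
\begin{equation}\label{theta}
\theta=1+\frac{2|h|^2}{R^2},\qquad z=\frac x\theta.
\end{equation}
Then \eqref{adm} holds and $|x-z|\le|h|^2/R$. Proposition \ref{three} gives
$$u(x+h)+u(x-h)-2u(x)\ge-\frac{2L}R|h|^2,$$
so $u+\frac LR|x|^2$ is convex in $B_{R/2}$. We apply Lemma \ref{semi}(i) with $\rho=R/2$ and $\Lambda=10L/R$, for which $\Lambda L^2=15$. For $x,y\in B_{R/4}$, it yields
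$$|Du(x)-Du(y)|\le(192|x-y|)^{\frac13}+\frac{30L}R|x-y|\le30\,|x-y|^{\frac13}.$$
It remains to note that $R/4>\sqrt\delta/30$.
\end{proof}

\section{Regular points, generic regularity and global solutions}\label{S5}

We now describe the free boundary. By Lemma \ref{lip}, there is no loss of generality in working in the setting of Proposition \ref{formula}. There, the free boundary points are the zeros of $F$ in $G$. For such a point $x_0$, the set of unit vectors
$$N(x_0)=\Big\{\frac{y-x_0}{|y-x_0|}:\ y\in\partial G,\ \gamma(y)=|y-x_0|\Big\}$$
is compact and nonempty. We call $x_0$ \emph{regular} if $0\notin\conv N(x_0)$, and \emph{singular} otherwise. The next theorem shows that regular points are exactly those at which $K$ has positive density, so the definition does not depend on $G$.

\begin{theorem}\label{dich}
Let $x_0$ be a free boundary point and let $r=\dist(x_0,\partial G)$.
\begin{enumerate}
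\item[(i)] If $x_0$ is regular, then $u$ is of class $C^{1,\frac13}$ in a neighbourhood of $x_0$. In suitable coordinates, $K$ coincides near $x_0$ with $\{x_d\le g(x_1,\dots,x_{d-1})\}$, where $g$ is Lipschitz and semiconcave.
\item[(ii)] If $x_0$ is singular, there is a unit vector $e$ such that
$$|(x-x_0)\cdot e|\le\frac d{2r}\,|x-x_0|^2\qquad\text{for all }x\in K\cap G.$$
\end{enumerate}
\end{theorem}

\begin{proof}
Assume $x_0=0$.

(i) There are a unit vector $\nu$ and $c>0$ such that $e\cdot\nu\ge2c$ on $N(0)$. By compactness, if $x$ is near $0$, every $y$ attaining the maximum in $F(x)$ satisfies $(y-x)\cdot\nu\ge c|y-x|$. So the lower right derivative of $F$ in the direction $\nu$ is at least $c$ near $0$, and
\begin{equation}\label{mono}
F(x+t\nu)\ge F(x)+ct\quad\text{for small }|x|\text{ and small }t\ge0.
\end{equation}
Since $F$ is $1$-Lipschitz, $\{F\le0\}$ is locally the subgraph, in the direction $\nu$, of a Lipschitz function $g$. Near $0$, $F$ is a maximum of functions with uniformly bounded Hessians. So $F\le C|x-x'|^2$ at the midpoint of any two points $x,x'$ of the graph. By \eqref{mono}, this midpoint lies at most $C|x-x'|^2/c$ above the graph, which means that $g$ is semiconcave.

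By \eqref{mono} again, $F(-t\nu)\le-ct$, so $u$ vanishes in $B_{ct}(-t\nu)$ for small $t>0$. We apply Theorem \ref{main}, rescaled to $B_{r/2}(-t\nu)$. It shows that $u$ is $C^{1,\frac13}$ in the ball of centre $-t\nu$ and radius $\frac1{30}\sqrt{crt/2}$. For small $t$, this ball contains $B_t$.

(ii) By Carath\'eodory's theorem, $\sum_{i=0}^d\lambda_ie_i=0$ for some $e_i\in N(0)$ and $\lambda_i\ge0$ with $\sum\lambda_i=1$ and $\lambda_0\ge1/(d+1)$. We have $F>0$ in each ball $B_r(re_i)$, so $x\cdot e_i\le|x|^2/(2r)$ for $x\in K\cap G$. It follows that $-\lambda_0\,x\cdot e_0\le(1-\lambda_0)|x|^2/(2r)$, and we take $e=e_0$.
\end{proof}

By Corollary \ref{char}, the singular set can be any compact subset of a hyperplane. However, it disappears under an arbitrarily small perturbation of the data.

\begin{theorem}\label{generic}
Let $G\subset\R^d$ be bounded and open. Let $\mathcal G$ be the set of positive $1$-Lipschitz functions on $\partial G$, with the uniform metric. For $\gamma$ in an open and dense subset of $\mathcal G$, the solution with boundary values $b(\gamma)$ has no singular points. In particular, it is of class $C^{1,\frac13}$ in a neighbourhood of its contact set.
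\end{theorem}

\begin{proof}
The contact set stays at distance at least $\min\gamma$ from $\partial G$. The conditions $F(x)=0$ and $0\in\conv N(x)$ are preserved under limits of the pair $(\gamma,x)$. Hence the data with no singular points form an open set.

To prove density, let $\gamma\in\mathcal G$, let $0<2\epsilon<\min\gamma$, and let $y_1,\dots,y_n$ be an $\epsilon$-net in $\partial G$. For $0<t<\epsilon$, the function
$$\gamma_t(y)=t+\max_i\big(\gamma(y_i)-|y-y_i|\big)$$
belongs to $\mathcal G$ and is within $2\epsilon$ of $\gamma$. By the triangle inequality, the associated function $F$ is given by the same formula on all of $\R^d$. By the equality case, at a zero $x$ of $F$ the set $N(x)$ consists of the directions from $x$ to the points $y_i$, $i\in I$, where
$$I=\{i:\ |x-y_i|=\gamma(y_i)+t\}.$$
If $x$ is singular, then $0$ is a subgradient at $x$ of the convex function $\max_{i\in I}\big(|\cdot-y_i|-\gamma(y_i)\big)$. The minimum of this function over $\R^d$ is therefore $t$. There are finitely many sets $I$, so singular points occur for only finitely many $t$.

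The last assertion follows from Theorem \ref{dich}, since $K$ is compact.
\end{proof}

For solutions in the whole space, no assumption on the thickness of the contact set is needed.

\begin{theorem}\label{global}
Let $u$ be a solution of \eqref{P} in $\R^d$ with $K\ne\emptyset$. Then $u$ is convex and
$$|Du(x)-Du(y)|^3\le12\,|x-y|,\qquad x,y\in\R^d.$$
The constant is attained by $u=b(|x_1|)$.
\end{theorem}

\begin{proof}
Assume $u(0)=0$, so that $u\le b(|x|)$ by Lemma \ref{lip}. For large $\rho$, put $\delta=\rho^{-1/2}$ and
$$\eta=b(\rho)-b(\rho-\delta)\le(3\rho)^{\frac13}\rho^{-\frac12}.$$
Let $v$ be the solution in $B_\rho$ with boundary values $(u-\eta)_+$. By comparison,
$$(u-\eta)_+\le v\le\min\{u,\ b(|x|-\delta)\}.$$
So $v$ vanishes in $B_\delta$, and after rescaling Proposition \ref{three} applies to it with $R^2=\rho\delta/40$. As $\rho\to\infty$, we have $R\to\infty$ and $\eta\to0$. For fixed $x$ and $h\neq0$, and $\theta$ as in \eqref{theta}, we obtain for large $\rho$
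$$u(x/\theta)-\eta\le\tfrac12u(x+h)+\tfrac12u(x-h).$$
Since $\theta\to1$, the function $u$ is convex. The estimate is then Lemma \ref{semi}(ii). For $b(|x_1|)$, equality holds at the points $\pm(1,0,\dots,0)$.
\end{proof}

\begin{remark}
Suppose that the right-hand side in \eqref{P} is a positive continuous function $f$, as in \cite{RTU}. By the stability of viscosity solutions, every blow-up limit at a free boundary point $x_0$ is $f(x_0)^{1/3}$ times a global solution. All such limits are therefore convex and $C^{1,\frac13}$. Theorem \ref{main} itself is proved only for constant $f$.
\end{remark}

\bigskip
\begin{center}
{\sc Appendix: An explicit example with a corner}
\end{center}
\medskip

Fix $0<\alpha<\pi/2$ and define, in the plane,
$$u(x)=\begin{cases}(\cos\alpha)^{\frac23}\,b(x_1)+(\sin\alpha)^{\frac23}\,b(|x_2|)&\text{if }|x_2|\le x_1\tan\alpha,\\[2pt] b(x_1\cos\alpha+|x_2|\sin\alpha)&\text{otherwise.}\end{cases}$$
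On the two rays $x=te_\pm$, $t\ge0$, where $e_\pm=(\cos\alpha,\pm\sin\alpha)$, both formulas give $u=b(t)$ and $Du=b'(t)e_\pm$. So $u$ is of class $C^1$.

We check that $u$ solves \eqref{P}. On the contact set, test functions have zero gradient. In $\{u>0\}$, away from the two rays and from the positive $x_1$-axis, $u$ is smooth and $\Dinf u=1$. On the rays, the gradient of a test function is tangent to the ray, and both viscosity inequalities follow from $(b')^2b''=1$. On the positive $x_1$-axis, no $C^2$ function touches $u$ from above, and a function touching from below has infinity Laplacian at most $\cos^2\alpha$.

The contact set is the sector $\{x_1\cos\alpha+|x_2|\sin\alpha\le0\}$. Thus the origin is a regular point at which the free boundary has a corner, and the graph in Theorem \ref{dich}(i) need not be $C^1$. Moreover, $u$ is not a function of the distance to its contact set. Its gradient is H\"older continuous with exponent $1/3$, and no better, at every point of the positive $x_1$-axis. The exponent in Theorem \ref{main} is therefore optimal inside $\{u>0\}$ as well as on the free boundary. Adding dummy variables gives the same conclusions in every dimension $d\ge2$.

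\end{document}
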